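# The compressible Euler limit of the Boltzmann equation between diffusely reflecting plates, with boundary layers of arbitrary amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth planar solution of the compressible Euler equations in a slab is a limit of nonnegative solutions of the hard-sphere Boltzmann equation with Maxwell's boundary condition. The accommodation coefficients may be any numbers in $(0,1]$. The temperatures and tangential velocities of the walls are arbitrary smooth functions of time. A nonlinear compressible Prandtl layer of order one forms at each wall. We justify this layer in $L^\infty$, without smallness or analyticity, for as long as the Euler solution is smooth.

## 1. Introduction

### The problem

Let $Q$ be the symmetric bilinear hard-sphere collision operator, and write $v=(v_1,\bar v)\in\mathbb R\times\mathbb R^2$. We study

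$$\mathcal DF:=\partial_tF+v_1\partial_xF=\varepsilon^{-1}Q(F,F),\qquad 0<x<1. \tag{1}$$

The wall $x=0$ has accommodation coefficient $\alpha\in(0,1]$, smooth tangential velocity $W(t)$, and smooth temperature $\Theta(t)>0$. For $v_1>0$ we impose

$$F=\mathcal BF:=(1-\alpha)F(-v_1,\bar v)+\frac{\alpha\, e^{-|v-(0,W)|^2/2\Theta}}{2\pi\Theta^2}\int_{v_1'<0}|v_1'|F(v')\,dv'. \tag{2}$$

The wall $x=1$ has its own $\alpha,W,\Theta$. Everything done at $x=0$ is also done at $x=1$, by reflection.

For a state $U=(p,u,w,\theta)$ with $w\in\mathbb R^2$, put $\rho=p/\theta$ and

$$M_U=\rho(2\pi\theta)^{-3/2}e^{-|v-(u,w)|^2/2\theta}.$$

Write $[F]=\int F\,dv$ and $\psi=(1,v,|v|^2/2)$. The *moments* of $F$ are $[\psi F]$. The Euler system is

$$\partial_t[\psi M_U]+\partial_x[v_1\psi M_U]=0,\qquad u|_{x=0,1}=0. \tag{3}$$

Let $U^E$ solve (3), and set $P(t)=p^E(t,0)$. Since the wall is a particle path, $w^E(t,0)$ and $\theta^E(t,0)P^{-2/5}$ are constant. In particular, a pressure wave reaching an isothermal wall always creates a temperature mismatch.

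The mismatch is resolved on the scale $\zeta=x/\eta$, where $\eta=\sqrt\varepsilon$. Let $\mu=\mu_0\sqrt\theta$ and $\kappa=\kappa_0\sqrt\theta$ be the hard-sphere viscosity and heat conductivity. With $D=\partial_t+V\partial_\zeta$, the compressible Prandtl system is

$$\begin{gathered}p_\zeta=0,\qquad \rho_t+(\rho V)_\zeta=0,\qquad \rho Dw=(\mu w_\zeta)_\zeta,\\ \tfrac52\rho D\theta-Dp=(\kappa\theta_\zeta)_\zeta+\mu|w_\zeta|^2.\end{gathered} \tag{4}$$

Let $\mathcal S$ denote the smooth functions on $[0,T]\times[0,\infty)$ that decay, with all their derivatives, faster than any power of the second variable. A *layer* is a smooth solution of (4) with $\theta>0$, $p=P$, and

$$(V,w,\theta)|_{\zeta=0}=(0,W,\Theta),\qquad U^b:=\big(0,0,w-w^E(t,0),\theta-\theta^E(t,0)\big)\in\mathcal S.$$

Fix a smooth cutoff $\chi$ equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty)$. Given a layer at each wall, define

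$$U^0=U^E+\chi(x)U^b(t,x/\eta)+(\text{the term at }x=1),\qquad M=M_{U^0}.$$

Fix $\theta_*$ larger than the maximum of the Euler and layer temperatures. Put $\omega=e^{|v|^2/8\theta_*}$ and $\|F\|=\sup\omega|F|$, where the supremum is over all variables, including boundary traces. Solutions of (1) are mild solutions.

### The result

**Theorem.** Let $U^E\in C^\infty([0,T]\times[0,1])$ be any solution of (3) with $p,\theta>0$, and let the wall data be arbitrary as above.

**(a)** At each wall there is a layer on the whole interval $[0,T]$.

**(b)** For any choice of layers and all small $\varepsilon$, problem (1)–(2) has a solution $F^\varepsilon\ge0$ on $[0,T]$ with

$$\|F^\varepsilon-M\|\le C\sqrt\varepsilon. \tag{5}$$

Every nonnegative initial datum within distance $\varepsilon^3$ of $F^\varepsilon(0)$ also generates such a solution. Each is the only solution of finite norm with its initial datum.

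**(c)** At $x=0$, the stress and heat flux of these solutions satisfy

$$[v_1(\bar v-W)F^\varepsilon]=-\sqrt\varepsilon\,\mu w_\zeta|_{\zeta=0}+O(\varepsilon),$$

$$\tfrac12[v_1|v-(0,W)|^2F^\varepsilon]=-\sqrt\varepsilon\,\kappa\theta_\zeta|_{\zeta=0}+O(\varepsilon).$$

**(d)** Suppose that $U^E(0,\cdot)$ is constant near each wall, and that for small $t$ the wall data $(W,\Theta)$ equal the corresponding constants $(w,\theta)$. Then one can take layers with $U^b(0,\cdot)=0$ and the exactly Maxwellian datum $F^\varepsilon(0)=M_{U^E(0)}$.

It follows that $F^\varepsilon\to M_{U^E}$ uniformly away from the walls. In $L^r_{x,v}$ with $1<r<\infty$, the error has exact order $\varepsilon^{1/(2r)}$ at any time when a layer is nontrivial. The proof also justifies the expansion in $\sqrt\varepsilon$ to every finite order.

### Previous results

Without walls, the smooth Euler limit is due to Nishida [Ni] and Caflisch [Ca], and initial layers were treated by Lachowicz [La]. For recent work on planar flows with shocks, see [CKK].

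With walls, the best results known to me are the following, all in a three-dimensional half-space.

- Guo, Huang and Wang [GHW] treat specular reflection, $\alpha=0$.
- Jiang, Luo and Tang [JLT1] treat $\alpha$ of order $\sqrt\varepsilon$.
- The same authors [JLT2] treat $\alpha=1$, assuming that the wall velocity and temperature match the Euler trace.
- Jiang and Wu [JW] treat every fixed $\alpha\in(0,1]$, for perturbations of size $\sqrt\varepsilon$. Their limit is linear acoustics.

In all four, the viscous layers are linear and their amplitude tends to zero. Nonlinear Prandtl layers have been derived at vanishing Mach number, in analytic settings [KN, JWWZ]. Other related works concern the Navier–Stokes approximation near equilibrium [DL] and steady heat transfer [DLYZ].

The theorem gives, to my knowledge, the first compressible Euler limit with a nonlinear boundary layer of order one. It settles the smooth planar problem with no restriction on slip, temperature ratio or time interval. Flows that depend on the tangential space variables are not covered.

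### Method

We use the central idea of [JW], which goes back to Sone [So]. For $\alpha>0$, the Knudsen problem has only one solvability condition, but requiring decay at infinity supplies Dirichlet data for the viscous layer. We apply this idea around a nonlinear layer.

Two new ingredients are needed. The first is global solvability of (4) for large data (§3). The second is a uniform stability estimate (§5). Since $\partial_xU^0$ has size $\varepsilon^{-1/2}$, the usual energy method loses a factor $e^{Ct/\sqrt\varepsilon}$. We remove this loss with a kinetic version of Alinhac's good unknown [Al]; see [LXY] for a related use in fluid boundary layers. We also use Caflisch's splitting [Ca] and Guo's $L^2$–$L^\infty$ method [Gu].

## 2. Collision estimates

Write $2Q(G,R)=-\nu_GR+\mathcal K_GR$, where $\nu_G$ is the collision frequency of $G$. For a Maxwellian $M_U$, let $\mathcal L_U=-2Q(M_U,\cdot)$.

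We use three classical facts [CIP]. The operator $Q$ has zero moments, and $\nu_{M_U}\asymp\langle v\rangle$. Also, if $R=M_U\varphi+R^\perp$, where $\varphi$ is a collision invariant and $R^\perp$ has zero moments, then

$$[R\,\mathcal L_UR/M_U]\ge c\,[\langle v\rangle (R^\perp)^2/M_U]. \tag{6}$$

**Lemma 1.** Let $|G|\le e^{-|v-z|^2/2\vartheta}$ and $\varpi=e^{b|v-z'|^2}$, with $0<b<1/(2\vartheta)$. Locally uniformly in these parameters, for $N\ge0$ and $\delta>0$,

$$\|\varpi\mathcal K_GR\|_{L^2(|v|\ge N)}\le C(1+N)^{-1/2}\|\varpi R\|_{L^2}, \tag{7}$$

$$|\varpi\mathcal K_GR|\le\delta\|\varpi R\|_{L^\infty}+C_\delta[|R|], \tag{8}$$

$$|\varpi Q(R,R')|\le C\langle v\rangle\|\varpi R\|_{L^\infty}\|\varpi R'\|_{L^\infty}. \tag{9}$$

If $\varpi'$ is a second such weight, (8) also holds for the truncated weights $\min(\varpi,l\varpi')$, uniformly in $l\ge1$.

*Proof.* Normalize $z=0$ and $\vartheta=1$. Put $X=|v-v'|$ and $Y=(|v|^2-|v'|^2)/X$. By the explicit hard-sphere formula [CIP], the gain kernel is at most $CX^{-1}e^{-(X+Y)^2/8}$. Moreover $\varpi(v)/\varpi(v')=e^{bXY+O(X)}$.

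The form $(X+Y)^2/8-bXY$ is positive definite for $0<b<1/2$. The weighted loss kernel is Gaussian in both variables, and translating velocities changes $Y$ by $O(1)$. Hence the kernel of $\varpi\mathcal K_G\varpi^{-1}$ is bounded by

$$k(v,v')=CX^{-1}e^{-cX^2-cY^2}.$$

This kernel is symmetric and satisfies Grad's bounds $\int k\,dv'\le C/\langle v\rangle$ and $\int k^2dv'\le C$. Schur's test gives (7).

For (8), discard the regions where $|v|$ is large or $X$ is very small or very large. On the remaining region the kernel and the weights are bounded. The truncated version follows because a ratio of minima is at most the larger of the two ratios. Finally, (9) holds because $\varpi(v)\varpi(v_*)$ is conserved in collisions. ∎

Consider functions of $v$ that depend smoothly on parameters, which also determine a state $U$. Such a function is *of class $\mathcal G$* if it and all its parameter derivatives are $O(M_U^a)$ for every $a<1$, locally uniformly in the parameters. By (9), $Q$ preserves this class.

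The inverse $\mathcal L_U^{-1}$, acting on functions with zero moments, also preserves it. Indeed, (6) gives $g=\mathcal L_U^{-1}s\in L^2(M_U^{-1})$. The identity $\nu g=s+\mathcal Kg$ and the bound on $\int k^2$ give $g=O(M_U^{1/2})$. Then (8), with truncated weights and $l\to\infty$, gives $g=O(M_U^a)$. Smoothness follows from the resolvent identity, each use of which costs an arbitrarily small loss in $a$.

## 3. Global existence of the layer

We prove (a). Auxiliary notation in this section is local to it.

In the mass coordinate $y=\int_0^\zeta\rho$, we have $D=\partial_t$ and $\partial_\zeta=\rho\partial_y$. Conversely, given $(w,\theta)(t,y)$, the formulas

$$\zeta=P^{-1}\int_0^y\theta,\qquad V=\partial_t\zeta \tag{10}$$

produce a solution of the continuity equation with $V|_{\zeta=0}=0$. This change of variables preserves $\mathcal S$.

Put $\theta=P^{2/5}\vartheta$ and use the time variable $\frac25\kappa_0\int P^{4/5}dt$. Then (4) becomes

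$$w_t=\gamma(aw_y)_y,\qquad \vartheta_t=(a\vartheta_y)_y+b(t)\,a|w_y|^2,\qquad a=\vartheta^{-1/2}. \tag{11}$$

Here $\gamma>0$ is constant and $b>0$ is smooth. The far-field values $(w_\infty,\vartheta_\infty)$ are constant.

Extend the data smoothly to a larger time interval, so that the wall values equal the far-field values near its left endpoint. Start from the constant solution. System (11) is parabolic with diagonal principal part, so it has a smooth local solution that differs from the constant by a rapidly decaying function.

This solution continues as long as $\vartheta$ stays bounded below and that difference stays bounded in $L^\infty_tH^1\cap L^2_tH^2$. Indeed, the higher-order and weighted energy estimates have Gronwall coefficient $C(1+\|(w_y,\vartheta_y)\|_\infty^2)$, which is then integrable. We prove these bounds on any finite existence interval, with right endpoint $T_*$.

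**Step 1: first bounds.** The maximum principle gives $|w|\le C$ and $\vartheta\ge c$, so $a\le C$. Testing the first equation with $w-w_\infty-(W-w_\infty)\chi(y)$ gives

$$\iint a|w_y|^2\le C.$$

**Step 2: exponential integrability.** Choose $L$ above the wall and far-field values of $\vartheta$, and set

$$g=\cosh\big(\lambda(\vartheta-L)_+\big)-1,\qquad f=N+|w|^2.$$

Then $g'^2\le2gg''$ and $0\le g'\le\lambda(g+1)$. No boundary terms arise, and

$$\frac d{dt}\int gf=-\int a\Big(g''f\vartheta_y^2+2(1+\gamma)g'\vartheta_y\,w\cdot w_y+(2\gamma g-bg'f)|w_y|^2\Big).$$

For large $N$, the mixed term is at most $Ng''\vartheta_y^2+\gamma g|w_y|^2$ in absolute value. Next choose $\lambda$ so small that $bg'f\le\gamma(g+1)$. The right side is then at most $\gamma\int a|w_y|^2$, so $\int g\le C$. Jensen's inequality gives, for intervals with $|I|\le1$,

$$\int_Ia^{-1}dy\le C|I|\sqrt{\log(e/|I|)}. \tag{12}$$

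**Step 3: $w$ is uniformly continuous in $y$, uniformly for $t<T_*$.** Choose a smooth $Z_0(t)$, vanishing near the starting time, with $Z_0'\ge|W'|$. Solve $Z_t=\gamma(aZ_y)_y$ with wall value $Z_0$ and zero initial value. Put $z=-Z_y$.

For a unit vector $e$, the function $n=a(z+e\cdot w_y)$ satisfies $(n/a)_t=\gamma n_{yy}$ and $n_y(t,0)\le0$. The maximum principle gives $n\ge0$. Therefore

$$|w_y|\le z,\qquad 0\le Z\le C,\qquad \int z\le C.$$

After even extension to $\mathbb R$,

$$z_t=\gamma(az)_{yy}+2Z_0'\,\delta_0. \tag{13}$$

Since $a\le C$, equation (13) shows that $\int\langle y\rangle z\le C$ and that $z(t)$ converges weakly to a finite measure $z_*$ as $t\uparrow T_*$. It suffices to prove that $z_*$ has no atoms.

Suppose that it has an atom at $y_0\ge0$. Set

$$r=2^{-j},\qquad s=\frac{y-y_0}r,\qquad h_0=\frac1{1+s^2},\qquad h_1=|s|h_0.$$

The sum $\sum_jh_1(2^js)$ is bounded uniformly in $s$. Hence $\int h_1\,dz_*\le1/j$ for infinitely many $j$. Take such a $j$, large.

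We have $h_0''\le Ch_0$ and $h_1''\ge-6h_1$ in distributions. So (13) and Gronwall's lemma give, for $T_*-r^2\le t<T_*$,

$$\int h_1z(t)\le C/j,\qquad \int h_0z(t)\ge c.$$

Consequently, for a large fixed $L'$, the interval $I=\{|y-y_0|\le L'r/j\}$ satisfies $\int_Iz(t)\ge c/2$. By Cauchy–Schwarz and (12),

$$\int_{T_*-r^2}^{T_*}\int_Iaz^2\ge c\,r\sqrt j.$$

On the other hand, test the equation for $Z$ with $Z-Z_0$ times the square of a cutoff at scale $r$ around $y_0$. Since $Z$ and $a$ are bounded, the same integral is at most $Cr$. This is a contradiction.

**Step 4: the $H^1$ bound.** Put $\sigma=aw_y$, $\phi=2\sqrt\vartheta$, and $E=\frac12\int(a|w_y|^2+\phi_y^2)$. The equations become $w_t=\gamma\sigma_y$ and $\phi_t=a\phi_{yy}+b|\sigma|^2$. They give

$$E'+\gamma\int|\sigma_y|^2+\int\frac{\phi_t^2}a=\int\Big(\frac ba-\frac14\Big)\phi_t|\sigma|^2-(\sigma\cdot w_t+\phi_y\phi_t)|_{y=0}.$$

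The integral on the right is at most $\frac14\int\phi_t^2/a+C\int|\sigma|^4/a$.

By Step 3, there is a partition of unity $\sum\chi_i^4=1$, at a fixed scale, such that $w$ oscillates by at most $\delta$ on each support. Let $w_i$ be the value of $w$ at the left endpoint of that support. Then

$$\int\chi_i^4\frac{|\sigma|^4}a=-\int(w-w_i)\cdot(\chi_i^4|\sigma|^2\sigma)_y.$$

Cauchy–Schwarz and summation yield

$$\int|\sigma|^4/a\le C\delta^2\int|\sigma_y|^2+C_\delta E.$$

At the wall, $w_t$ and $\phi_t$ are prescribed and bounded. The trace inequality on $[0,1]$, the equation for $\phi$, and (12) give

$$|\sigma(0)|+|\phi_y(0)|\le C\Big(1+E+\|\sigma_y\|_2+\big(\textstyle\int\phi_t^2/a\big)^{1/2}\Big).$$

For small $\delta$, Gronwall's lemma now bounds $E$ and the time integrals of both dissipation terms. The bound on $\|\phi_y\|_2$, together with (12), bounds $\vartheta$ from above. The required $L^\infty_tH^1\cap L^2_tH^2$ bounds follow from these estimates and (11). This proves (a). ∎

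## 4. Approximate solutions

**Proposition 2.** For each $n$ there is a function $F^{\rm app}$ that satisfies both wall conditions exactly and, for every $a<1$ and all small $\varepsilon$,

$$|F^{\rm app}-M|\le C_a\eta M^a,\qquad \|\mathcal DF^{\rm app}-\varepsilon^{-1}Q(F^{\rm app},F^{\rm app})\|\le C\varepsilon^n. \tag{14}$$

In case (d), one can also arrange $\|F^{\rm app}(0)-M_{U^E(0)}\|\le C\varepsilon^n$.

### 4.1. Chapman–Enskog reduction

An expression has *weight $j$* if it is a finite sum of products of $x$-derivatives of $U$, of total order $j$, with coefficients $g(U,v)$ of class $\mathcal G$.

Set $G_0=M_U$, $\mathcal U=[\psi M_U]$, and $J_j=[v_1\psi G_j]$. Let $D_i$ be the derivation that commutes with $\partial_x$ and satisfies $D_i\mathcal U=-\partial_xJ_i$. Define $G_{l+1}$, with zero moments, by

$$\mathcal L_UG_{l+1}=-v_1\partial_xG_l-\sum_{i+j=l}D_iG_j+\sum_{\substack{i+j=l+1\\ i,j\ge1}}Q(G_i,G_j).$$

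The moments of the right side are $-\partial_xJ_l-D_l\mathcal U=0$. So $G_{l+1}$ is well defined, and it has weight $l+1$. The flux $J_1$ is the Navier–Stokes–Fourier flux. For $j\ge1$, the mass component of $J_j$ is zero.

For any smooth $U$, put

$$F_N(U)=\sum_{j\le N}\varepsilon^jG_j,\qquad e_N(U)=\partial_t\mathcal U+\sum_{j\le N}\varepsilon^j\partial_xJ_j.$$

Let $G_j'$ be the linearization of $G_j$ with respect to $\mathcal U$. By construction,

$$\mathcal DF_N-\varepsilon^{-1}Q(F_N,F_N)=\sum_{j\le N}\varepsilon^jG_j'e_N+\sum_{l=N}^{2N}\varepsilon^l(\text{terms of weight }l+1). \tag{15}$$

### 4.2. The three expansions

We solve $e_\infty(U)=0$ in formal power series in $\eta$.

*Outer series.* Write $U=\sum\eta^kU_k(t,x)$ with $U_0=U^E$. For $k\ge1$, $U_k$ solves the linearized Euler system with a source determined by earlier terms.

*Inner series.* Set $x=\eta\zeta$, $u=\eta V$, and $Y=(p,V,w,\theta)=\sum\eta^kY_k(t,\zeta)$. Multiply the normal momentum equation by $\eta$. The system becomes (4) plus terms carrying positive powers of $\eta$. Take $Y_0$ to be the given layer. Then $Y_k$ solves the linearization of (4) at $Y_0$, with a source determined by earlier terms.

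*Matching.* Taylor expansion of the outer series at $x=\eta\zeta$ gives a series $\sum\eta^k\bar Y_k$, whose coefficients are polynomials in $\zeta$. We require $Y_k-\bar Y_k\in\mathcal S$.

The polynomial $\bar Y_k$ is determined by $U_0,\dots,U_k$, except for the additive term $u_{k+1}(t,0)$ in $\bar V_k$. If the outer equations hold through order $k$, then $\bar Y$ satisfies the inner equations through order $k$, whatever the value of that term.

*Knudsen series.* Expand $\sum\varepsilon^jG_j$, evaluated on the inner series, at $\zeta=\eta\xi$. This gives $\sum\eta^k\hat F_k(t,\xi,v)$, where $\hat F_k$ is polynomial in $\xi$ with coefficients of class $\mathcal G$. The leading term is $M_0=M_{(P,0,W,\Theta)}$, and $\mathcal BM_0=M_0$.

Let $dM_0$ and $\mathcal L_0$ be the differential of $U\mapsto M_U$ and the linearized operator at this state. Then

$$\hat F_k=dM_0(p_k,0,w_k,\theta_k)|_{\zeta=0}+(\text{terms determined by }Y_0,\dots,Y_{k-1}). \tag{16}$$

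We add a correction $\sum_{k\ge1}\eta^kK_k(t,\xi,v)$. With $K_k=0$ for $k\le0$, it must satisfy

$$\begin{gathered}v_1\partial_\xi K_k+\mathcal L_0K_k=-\partial_tK_{k-2}+\sum_{j=1}^{k-1}Q(2\hat F_j+K_j,K_{k-j}),\\ (I-\mathcal B)(K_k+\hat F_k)|_{\xi=0}=0.\end{gathered} \tag{17}$$

### 4.3. Three linear problems

A function of class $\mathcal G$ is *exponentially decaying* if each of its defining bounds holds with an extra factor $e^{-\sigma\xi}$. The rate $\sigma>0$ may depend on the bound.

**Lemma 3.**

(i) The linearized Euler system, with a smooth source and smooth prescribed values of $u$ at both walls, has a smooth solution.

(ii) The linearization of (4), with a source in $\mathcal S$ and smooth prescribed wall values of $(V,w,\theta)$, has a solution with $p,w,\theta,V_\zeta\in\mathcal S$.

(iii) Let $s(t,\xi,v)$ be exponentially decaying, let $g(t,v)$ be of class $\mathcal G$, and suppose $[v_1g]=\int_0^\infty[s]\,d\xi$. Then there are smooth $w'(t),\theta'(t)$ and an exponentially decaying $K$ such that

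$$v_1\partial_\xi K+\mathcal L_0K=s,\qquad (I-\mathcal B)\big(K|_{\xi=0}+g+dM_0(0,0,w',\theta')\big)=0.$$

*Proof.* In (i) and (ii) we extend the coefficients to earlier times, extend the data so that they vanish near the starting time, and solve from zero. All compatibility conditions then hold.

(i) Lift the boundary data and pass to the Lagrangian coordinate of $U^E$. Use pressure, velocity and entropy as unknowns. The system is symmetric hyperbolic, with the conservative boundary condition $u=0$, and only $p$ and $u$ carry space derivatives. Energy estimates control all time derivatives. Space derivatives of $p,u$ then follow from the equations, and those of the other unknowns follow by integration in time.

(ii) Integrate the pressure equation from infinity, and move the resulting pressure terms into the sources. Let $s_0$ be the source in the continuity equation. Subtract from the unknown $V$ the function

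$$\rho^{-1}\Big((\rho V)|_{\zeta=0}+\int_0^\zeta s_0\Big),$$

where $\rho$ is the background density. This removes $s_0$ and the wall value of $V$. The other sources stay in $\mathcal S$, because there $V$ multiplies only the $\zeta$-derivatives of the background $w,\theta$.

Divide the two remaining sources by $\rho$, and solve the linearized parabolic system in the mass coordinate with these sources and the prescribed wall values. Its principal part is diagonal and uniformly positive, so weighted energy estimates give a solution $(w^\sharp,\theta^\sharp)\in\mathcal S$.

Now apply (10) to the family $(w,\theta)+\lambda(w^\sharp,\theta^\sharp)$, and differentiate at $\lambda=0$ with $\zeta$ fixed. The result solves the required problem. Its last two components are

$$(w^\sharp,\theta^\sharp)-\Big(P^{-1}\int_0^y\theta^\sharp\Big)\partial_\zeta(w,\theta)\in\mathcal S.$$

The continuity equation then gives the assertion about $V_\zeta$.

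(iii) We use the following known theorem. It is due to Huang and Wang [HW] for $\alpha=1$ and to He, Jiang and Wu [HJW] for $0<\alpha<1$; see [JW, Lemma 3.3].

> Suppose that $s$ has zero moments, $\int_{v_1>0}v_1h\,dv=0$, $|s|\le e^{-\sigma\xi}M_0^{3/4}$ with $\sigma>0$, and $|h|\le M_0^{3/4}$. Then there is a unique triple $(K,w',\theta')$ with
> $$v_1\partial_\xi K+\mathcal L_0K=s,\qquad (I-\mathcal B)\big(K|_{\xi=0}+dM_0(0,0,w',\theta')\big)=h,$$
> and $|K|\le Ce^{-\sigma'\xi}M_0^{1/2}$ for some $\sigma'>0$. Moreover $|w'|+|\theta'|\le C$. The constants are independent of $s$ and $h$.

Translation and scaling reduce $M_0$ to the standard Maxwellian, so the constants are uniform in $t$.

To apply the theorem, choose polynomial multiples $e_i$ of $M_0$ with $[v_1\psi_je_i]=\delta_{ij}$. Subtract $-\sum_ie_i\int_\xi^\infty[\psi_is]$ from the unknown $K$. The new source has zero moments. The new boundary datum has zero flux, by the hypothesis and the identity $\int_{v_1>0}v_1(I-\mathcal B)F\,dv=[v_1F]$.

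To improve the exponent $1/2$ to any $a<1$, integrate along characteristics, first for $v_1<0$ and then for $v_1>0$, and apply (8) with truncated weights. Exponential decay is retained because $\nu/|v_1|\ge c$. Finally, difference quotients in $t$ solve problems of the same form, and applying the estimates to them repeatedly gives smoothness in $t$. ∎

### 4.4. The induction

Since $\sum\eta^k[v_1\hat F_k]=\eta\rho V$, the flux condition for (17) at order $k+1$ reads

$$(\rho V)_k|_{\zeta=0}=-\partial_t\int_0^\infty[K_{k-1}]\,d\xi. \tag{18}$$

Here $(\rho V)_k$ is the coefficient of $\eta^k$. Condition (18) holds for $k=0$. By the continuity equation, $V_0-\zeta u^E_x(t,0)$ is a function of $t$ plus an element of $\mathcal S$. We define $u_1(t,0)$ to be that function.

Suppose that all terms of order below $k$, and the wall values of $u_k$, have been constructed.

1. Solve (17) by Lemma 3(iii). Its flux condition is (18) at order $k-1$. This gives $K_k$ and the wall values of $w_k,\theta_k$. The still unknown $p_k$ in (16) plays no role, because it multiplies $M_0$, which $I-\mathcal B$ annihilates.
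2. Find $U_k$ by Lemma 3(i).
3. Determine $V_k(t,0)$ from (18). This involves only earlier terms, because $V_0(t,0)=0$.
4. Temporarily set $u_{k+1}(t,0)=0$, and subtract the equations for $\bar Y_k$ from those for $Y_k$. The source lies in $\mathcal S$, by the matching at lower orders. Solve by Lemma 3(ii). Then define $u_{k+1}(t,0)$ to be the limit of $V_k-\bar V_k$ as $\zeta\to\infty$. With this value, $Y_k-\bar Y_k\in\mathcal S$.

This constructs all three series.

*The initial layer in case (d).* Expand the outer kinetic series at $t=\varepsilon\tau$ as $\sum\eta^k\check F_k$. Add $\sum_{k\ge1}\eta^kI_k(\tau,x,v)$, where

$$\partial_\tau I_k+\mathcal L_{U^E(0,x)}I_k=-v_1\partial_xI_{k-2}+\sum_{j=1}^{k-1}Q(2\check F_j+I_j,I_{k-j}),\qquad I_k|_{\tau=0}=-\check F_k|_{\tau=0}.$$

The moments of $\check F_k|_{\tau=0}$ are an invertible affine function of $U_k(0,x)$. In step 2, choose this initial value so that the moments of $I_k$ tend to zero as $\tau\to\infty$. By induction they decay exponentially.

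Then (6) gives exponential decay of $I_k$ in the weighted $L^2$ space. Duhamel's formula and (8) give the pointwise bounds of class $\mathcal G$. The same argument applies to $x$-derivatives.

The $I_k$ and the initial values $U_k(0,\cdot)$, $k\ge1$, vanish in a fixed neighbourhood of the walls. By finite propagation speed, the outer corrections vanish near the walls on a fixed interval $[0,t_0]$. We take all wall layers to be trivial on that interval, so every compatibility condition holds.

### 4.5. Truncation

For large $N$, let

$$U^{\rm app}=\sum_{k\le N}\eta^k\big(U_k+\chi(x)U_k^b(t,x/\eta)+\text{the term at }x=1\big),$$

where

$$U_k^b=(p_k-\bar p_k,\ V_{k-1}-\bar V_{k-1},\ w_k-\bar w_k,\ \theta_k-\bar\theta_k),\qquad V_{-1}=\bar V_{-1}=0.$$

Then $U^{\rm app}=U^0+O(\eta)$, and all derivatives $\partial_t^i(\eta\partial_x)^jU^{\rm app}$ are bounded.

At distance at least $\eta^{1/2}$ from the walls, the layers are $O(\eta^\infty)$ and the outer equations apply. For $x\le\eta^{1/2}$, Taylor's formula and the inner equations give $e_N=O(\eta^{-1}(\eta\langle\zeta\rangle)^{N+1})$. Both statements also hold for derivatives. Hence

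$$(\eta\partial_x)^je_N(U^{\rm app})=O(\eta^{(N-1)/2}),$$

and the right side of (15) is $O(\eta^{(N-1)/2}M^a)$.

Add $\chi(x/\varepsilon^{3/4})\sum_{k\le N}\eta^kK_k(t,x/\varepsilon,v)$ to $F_N(U^{\rm app})$. On the support of this cutoff, $U^{\rm app}$ and $U^0$ tend uniformly to the wall state. So their Maxwellians and $M_0$ are interchangeable, at an arbitrarily small loss in $a$. There,

$$F_N(U^{\rm app})-\sum_{k\le N}\eta^k\hat F_k=O\big(\eta^{N+1}\langle\xi\rangle^{N+1}M^a\big).$$

By (17) and exponential decay, the added residual is $O(\eta^{N-1}M^a)$. In case (d), also add $\chi(t/\eta)\sum_{k\le N}\eta^kI_k$, which is estimated in the same way.

The remaining boundary error $g$, and its time derivative, are $O(\eta^{N+1}M_0^a)$. Subtract $\chi(x/\varepsilon^{3/4})\mathbf 1_{v_1>0}\,g$. Since $\mathcal B$ uses only outgoing values, (2) now holds exactly. Taking $N$ large proves Proposition 2. ∎

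## 5. Uniform linear stability

**Proposition 4.** For small $\varepsilon$, the problem

$$\mathcal DR=2\varepsilon^{-1}Q(F^{\rm app},R)+S,\qquad R=\mathcal BR,\qquad R(0)=R_0$$

has a unique solution of finite norm, and

$$\|R\|\le C\varepsilon^{-1}\|R_0\|+C\varepsilon^{-1/2}\|S/\langle v\rangle\|. \tag{19}$$

By (14), $\nu_{F^{\rm app}}\ge\nu_0\langle v\rangle$ for some $\nu_0>0$. A trajectory that crosses the slab is therefore damped by a factor at most $e^{-\nu_0/\varepsilon}$. So the damped transport problem is solved by a convergent series of reflections. The operator $\mathcal K_{F^{\rm app}}$ is a bounded perturbation, which gives existence and uniqueness. It remains to prove (19).

### 5.1. Splitting

Write $F^{\rm app}=M+\eta G$, so that $|G|\le CM^{3/4}$. Let $\mathcal L=\nu-\mathcal K$ be the linearized operator at $M$. Decompose $R=H+R_1$, where both parts satisfy the wall conditions and

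$$\mathcal DH+\varepsilon^{-1}\nu H=\varepsilon^{-1}\mathbf 1_{|v|>N}\mathcal KH+2\eta^{-1}Q(G,H)+S-Z,\qquad H(0)=R_0,$$

$$\mathcal DR_1+\varepsilon^{-1}\mathcal LR_1=2\eta^{-1}Q(G,R_1)+S_1,\qquad R_1(0)=0.$$

Here $N$ is a new large constant, and

$$S_1=\varepsilon^{-1}\mathbf 1_{|v|\le N}\mathcal KH+Z,\qquad Z=\tfrac12\mathbf 1_{|v|>\varepsilon^{-1/8}}\,R_1\,\mathcal D\log(M/\theta).$$

Throughout this section, $p,u,w,\theta,\rho$ are the fields of $U^0$. Put $f=R_1/\sqrt M$.

In the unknowns $(H,f)$, the definition of $Z$ cancels the cubic coefficient at large velocities. The remaining multiplication terms are absorbed by the damping. The existence argument above therefore gives a solution with $\omega H$ and $e^{\delta|v|^2}f$ bounded, for small $\delta>0$. This justifies the integrations below.

Let

$$A(t)=\iint\Lambda^{(x-1/2)\operatorname{sgn}v_1}\,\omega H^2\,dv\,dx.$$

The operator $\mathcal B$ is bounded on $L^2(\omega|v_1|dv)$. For a large fixed $\Lambda$, the outgoing boundary terms in $A'$ therefore dominate the incoming ones. Differentiating the weight costs only $O(|v_1|)$.

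Choose $N$ so that (7) absorbs the term $\mathbf 1_{|v|>N}\mathcal KH$. The term with $Q(G,H)$ is absorbed for small $\varepsilon$. The Gaussian decay of $\omega M$ gives $\|\omega^{1/2}Z\|_2\le C\varepsilon^{10}\|f\|_2$. We obtain

$$A(t)+\varepsilon^{-1}\int_0^tA\le C\Big(\|R_0\|^2+\varepsilon\|S/\langle v\rangle\|^2+\varepsilon^{10}\int_0^t\|f\|_2^2\Big). \tag{20}$$

### 5.2. The corrected energy

Let $d=\min(x,1-x)$ and $\mathsf c=(v-(u,w))/\sqrt\theta$. Let $w^b,\theta^b$ be the components of $U^0-U^E$. The singular part of $\partial_x\log M$ is the collision invariant

$$\Psi=\frac{\bar{\mathsf c}\cdot\partial_xw^b}{\sqrt\theta}+\ell\,\frac{|\mathsf c|^2-5}2,\qquad \ell=\frac{\partial_x\theta^b}\theta.$$

Put $\Phi=\theta\Psi/\rho$ and $q=\theta\rho^{-2}[\Psi^2M]$. We measure polynomials in $v$ by the size of their coefficients. Since $U^b\in\mathcal S$,

$$|\Phi|+|\partial_t\Phi|+d|\partial_x\Phi|\le\frac C{d+\eta},\qquad |q|+|\partial_tq|\le\frac C{(d+\eta)^2},\qquad \int_0^1|\ell|\,dx\le C. \tag{21}$$

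The fields $p$ and $u$ have no layer, and $|u|\le Cd$. Hence

$$\mathcal D\log(M/\theta)=\sqrt\theta\,\mathsf c_1(\Psi-\ell)+O(\langle v\rangle^3). \tag{22}$$

The cancellations rest on three identities, valid for every collision invariant $\varphi$:

$$[\mathsf c_1\Psi\varphi M]=0, \tag{23}$$

$$\rho\,[\mathsf c_1(\Psi-\ell)\varphi^2M]=2[\mathsf c_1\varphi M]\,[\Psi\varphi M], \tag{24}$$

$$\rho\,[\mathsf c_1\Psi^2\varphi M]=[\mathsf c_1\varphi M]\,[\Psi^2M]. \tag{25}$$

To check them, expand $\varphi$ in the basis $1,\mathsf c_1,\mathsf c_2,\mathsf c_3,e$, where $e=(|\mathsf c|^2-5)/2$. Then use parity and the Gaussian averages

$$\mathbb E\,e=-1,\qquad \mathbb E(\mathsf c_1^2e)=0,\qquad \mathbb E\,e^2=\mathbb E(\mathsf c_1^2e^2)=\tfrac52.$$

Define the displaced mass by

$$m=\int_0^x[R_1]\quad(x<\tfrac12),\qquad m=-\int_x^1[R_1]\quad(x>\tfrac12).$$

Its jump at $x=\frac12$ is harmless, because $\Psi$ vanishes near that point. Our good unknown and energy are

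$$f^\sharp=f-\frac m\rho\Psi\sqrt M,\qquad E=\frac12\iint\theta(f^\sharp)^2.$$

Thus $E=E_0+E_1+E_2$, where

$$E_0=\frac12\iint\theta f^2,\qquad E_1=-\int m[\Phi R_1],\qquad E_2=\frac12\int qm^2.$$

**Lemma 5.** Uniformly in small $\varepsilon$, we have $E\asymp\|f\|_2^2$ and $E'\le CE+C\varepsilon^{-2}A$.

*Proof.* Hardy's inequality gives $\|m/d\|_2\le C\|f\|_2$. By (21), $\|f^\sharp\|_2\le C\|f\|_2$.

Conversely, $m$ vanishes at the walls and solves

$$m_x+\ell m=[f^\sharp\sqrt M].$$

The integrating factor is bounded above and below, by (21). Hardy's inequality therefore gives $\|m/d\|_2\le C\|f^\sharp\|_2$, and hence $\|f\|_2\le C\|f^\sharp\|_2$. No smallness of the layer is used.

For the differential inequality, write $R_1=M\varphi+\sqrt Mf^\perp$ as in (6), and set

$$j=[(v_1-u)R_1]=\sqrt\theta\,[\mathsf c_1\varphi M],\qquad \mathsf N=\|\langle v\rangle^{1/2}f^\perp\|_2.$$

Let $\mathcal R$ denote any quantity bounded by

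$$C\big(\|f\|_2^2+\eta^{-1}\|f\|_2\mathsf N+\varepsilon^{-3/4}\mathsf N^2+\varepsilon^{-1}\|f\|_2\sqrt A\big).$$

*The term $E_0$.* At each wall, $M$ is a multiple of the wall Maxwellian. The reflection law for $f$ is therefore a contraction in $L^2(|v_1|dv)$, and the boundary terms have the good sign.

Since $Q(G,R_1)$ has zero moments, it pairs only with $f^\perp$. By Lemma 1 it contributes $\mathcal R$, as does $\varepsilon^{-1}\mathbf 1_{|v|\le N}\mathcal KH$. By (6) and the choice of $Z$,

$$E_0'+c\varepsilon^{-1}\mathsf N^2\le-\frac12\iint_{|v|\le\varepsilon^{-1/8}}\theta f^2\,\mathcal D\log(M/\theta)+\mathcal R.$$

On this velocity range,

$$|\mathcal D\log(M/\theta)|\le C\eta^{-1}\langle v\rangle^3\le C\varepsilon^{-3/4}\langle v\rangle.$$

The first bound controls the mixed terms, and the second controls the term quadratic in $f^\perp$. Both contribute $\mathcal R$. In the term containing $\varphi^2M$, removing the velocity cutoff costs an exponentially small multiple of $\|f\|_2^2$. Then (22) and (24) give

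$$E_0'+c\varepsilon^{-1}\mathsf N^2\le-\int j[\Phi R_1]+\mathcal R. \tag{26}$$

*The term $E_2$.* The mass flux vanishes at the walls. Integrating the mass balance gives $m_t=-j+r$, where $r$ is $-u[R_1]$ plus the primitive of $[S_1]$ from the nearer wall. By Hardy's inequality,

$$\|r/d\|_2\le C\big(\|f\|_2+\varepsilon^{-1}\sqrt A\big).$$

Together with (21), this gives

$$E_2'=-\int qmj+\mathcal R. \tag{27}$$

*The term $E_1$.* The function $m\Phi$ is a collision invariant that vanishes at the walls. Testing the equation for $R_1$ with it, and using the formula for $m_t$, we find

$$E_1'=\int j[\Phi R_1]-\int[v_1\partial_x(m\Phi)R_1]+\mathcal R.$$

By (21), $|\partial_x(m\Phi)|\le C(|m_x|+|m|/d)/(d+\eta)$. In the last integral we may therefore replace $R_1$ by $M\varphi$, and $v_1$ by $v_1-u$, with error $\mathcal R$. The part containing $m_x$ then vanishes by (23).

For the other part, differentiate the identity $[(v_1-u)\Phi\varphi M]=0$ in $x$, holding the polynomial $\varphi$ fixed. Since $u_x$ and $\partial_x\log M-\Psi$ have bounded coefficients,

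$$[(v_1-u)(\partial_x\Phi)\varphi M]=-[(v_1-u)\Phi\Psi\varphi M]+O\Big(\frac{|\varphi|}{d+\eta}\Big).$$

By (25), the first term on the right equals $-qj$. Hence

$$E_1'=\int j[\Phi R_1]+\int qmj+\mathcal R. \tag{28}$$

The singular terms in (26), (27) and (28) cancel exactly. Young's inequality absorbs the terms of $\mathcal R$ that contain $\mathsf N$. ∎

Combine Lemma 5 with (20) and Gronwall's lemma. The function $\varrho=[|R|]$ then satisfies

$$\sup_t\|\varrho(t)\|_{L^2(0,1)}\le C\big(\varepsilon^{-1/2}\|R_0\|+\|S/\langle v\rangle\|\big). \tag{29}$$

### 5.3. The pointwise bound

By (8),

$$|(\varepsilon\mathcal D+\nu_{F^{\rm app}})(\omega R)|\le\langle v\rangle\big(\delta\|R\|+\varepsilon\|S/\langle v\rangle\|\big)+C_\delta\varrho.$$

Extend $\varrho$ evenly and $2$-periodically in $x$. Let $J$ be the supremum of the outgoing fluxes of $|R|$, and put

$$B=\|R_0\|+\varepsilon\|S/\langle v\rangle\|+e^{-\nu_0/\varepsilon}\|R\|.$$

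Follow a backward characteristic through at most one specular reflection. The diffuse part of that reflection contributes at most $CJ$, and a second reflection requires crossing the slab. Therefore

$$\omega|R|(t,x,v)\le C(B+\delta\|R\|+J)+\frac{C_\delta}\varepsilon\int_0^te^{-\nu_0s/\varepsilon}\varrho(t-s,x-sv_1)\,ds. \tag{30}$$

At an outgoing boundary point, the first reflection already requires crossing the slab. There (30) holds without $J$.

We use (30) twice, each time first at outgoing points to estimate $J$. Bounding $\varrho$ by its supremum and fixing $\delta$ small gives

$$\|R\|\le CB+C\sup\varrho. \tag{31}$$

Next, Cauchy–Schwarz and the substitution $v_1\mapsto x-sv_1$ give

$$\int\langle v\rangle\omega^{-1}\varrho(t-s,x-sv_1)\,dv\le C(1+s^{-1/2})\|\varrho(t-s)\|_{L^2(0,1)}.$$

Integrating (30) against $\langle v\rangle\omega^{-1}$ thus yields, for any $\delta>0$,

$$J+\sup\varrho\le C(B+\delta\|R\|)+C_\delta\varepsilon^{-1/2}\sup_t\|\varrho(t)\|_{L^2}.$$

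Insert this into (31), choose $\delta$ and then $\varepsilon$ small, and use (29). This proves (19). ∎

## 6. Proof of the theorem

Part (a) was proved in §3. Take $F^{\rm app}$ from Proposition 2, with $n\ge4$.

**Existence.** The remainder $R=F-F^{\rm app}$ solves the problem of Proposition 4, with source $\varepsilon^{-1}Q(R,R)$ minus the residual of $F^{\rm app}$. By (9), (14) and (19), the associated fixed-point map $\mathcal T$ satisfies

$$\|\mathcal TR\|\le C\varepsilon^{-1}\|R_0\|+C\varepsilon^{n-1/2}+C\varepsilon^{-3/2}\|R\|^2,$$

$$\|\mathcal TR-\mathcal TR'\|\le C\varepsilon^{-3/2}(\|R\|+\|R'\|)\|R-R'\|.$$

If $\|R_0\|\le2\varepsilon^3$, then $\mathcal T$ is a contraction on a ball of radius $C'\varepsilon^2$. Together with (14), this gives a solution satisfying (5). If $\|R_0\|\le C\varepsilon^n$, we get the stronger bound $\|F-F^{\rm app}\|\le C\varepsilon^{n-1}$.

**Initial data.** In general, take $F^\varepsilon(0)=\max(F^{\rm app}(0),0)$. By (14), $F^{\rm app}$ can be negative only where $M^{1-a}\le C_a\eta$. For $a\ge3/4$, on that set,

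$$\omega|F^{\rm app}|\le CM^{1/4}\le C\eta^{1/(4(1-a))}.$$

Taking $a$ close to $1$ gives $\|R_0\|\le C\varepsilon^n$. In case (d), Proposition 2 gives the same bound for $F^\varepsilon(0)=M_{U^E(0)}$. In either case, every datum within $\varepsilon^3$ of $F^\varepsilon(0)$ has $\|R_0\|\le2\varepsilon^3$.

**Positivity and uniqueness.** Fix $\varepsilon$, and let $F_\pm$ be the positive and negative parts of $F$. Since $\nu_F\ge0$,

$$\mathcal DF_-\le2\varepsilon^{-1}Q^+(F_+,F_-),$$

where $Q^+$ is the gain term. At the walls, $F_-\le\mathcal BF_-$, and $\mathcal B$ conserves mass flux. By the Gaussian bound on $F$, the function $y(t)=\iint F_-$ satisfies

$$y'\le C\iint\langle v\rangle F_-\le C(Ly+e^{-L})\qquad\text{for every }L\ge1.$$

Since $y(0)=0$, we get $y(t)\le e^{(Ct-1)L}$. Letting $L\to\infty$ gives $y=0$ for $t<1/C$, and iteration gives $F\ge0$ on $[0,T]$. The same argument applied to $\iint|F-\tilde F|$ proves uniqueness. This completes (b) and (d).

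**Wall fluxes.** At $x=0$, in the weighted norm,

$$F^\varepsilon=M_{U^{\rm app}}+\varepsilon G_1(U^{\rm app})+\eta K_1+O(\varepsilon).$$

Since $V_0(t,0)=0$, we have $u^{\rm app}(t,0)=O(\varepsilon)$. The Maxwellian therefore contributes $O(\varepsilon)$ to both fluxes in (c).

The equation for $K_1$ is homogeneous. So $[v_1\psi K_1]$ is independent of $\xi$, and it vanishes by decay.

Finally, $\varepsilon G_1$ contributes the Navier–Stokes–Fourier fluxes. At the wall, $w^{\rm app}-W=O(\eta)$ and $\varepsilon\partial_x(w^{\rm app},\theta^{\rm app})=\eta(w_\zeta,\theta_\zeta)+O(\varepsilon)$. This gives (c). ∎
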